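\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title{Doubling in Floer Theory: Brake Orbits in Potential Wells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the action filtration in the Floer theory of a cotangent bundle to count brake orbits of mechanical systems. We prove that every compact potential well of dimension at least two contains two geometrically distinct brake orbits, with no assumption on its topology and no nondegeneracy assumption. When the brake orbits are nondegenerate, we prove that their number exceeds the sum of the mod 2 Betti numbers of the well. The arguments use generating functions and Smith theory, and no holomorphic curves.
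\end{abstract}
\maketitle

\section{Introduction}

Floer theory was invented to produce periodic orbits. For a cotangent bundle, Viterbo's theorem computes the Floer groups in terms of the base. In \cite{Lip}, Lipyanskiy showed that this computation is a matter of soft topology: a family of loops in the base pulls back to a semi-infinite cycle, and the theorem becomes a Thom isomorphism. The groups alone, however, do not distinguish a new orbit from an iterate of an old one. In this paper we show that equally soft methods, applied to the action filtration, can make this distinction in one of the oldest problems of the subject.

Let $Q$ be a manifold of dimension $n\geq 2$, and let $H:T^*Q\to\R$ be smooth, superlinear and even in $p$, with $H_{pp}$ positive definite. Put $V(q)=H(q,0)$. The basic example is $H=\frac12|p|^2+V(q)$. We work at energy $0$. A \textbf{well} is a compact component $N$ of $\{V\leq 0\}$ with nonempty boundary, on which $0$ is a regular value of $V$. A \textbf{brake orbit} is a trajectory that starts at rest on $\partial N$ and comes to rest again. It then retraces its path, so it is periodic. We identify a brake orbit with its reverse and its iterates.

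Seifert \cite{Sei} found a brake orbit when $N$ is a disk, and suggested that there should then be $n$ of them. Bolotin \cite{Bol} proved that every well of a mechanical system contains one brake orbit (see also \cite{GZ}). The multiplicity results known to us restrict the well. Bolotin and Kozlov \cite{BK} bound the number of brake orbits from below by the rank of $\pi_1(N/\partial N)$. Giamb\`o, Giannoni and Piccione obtain two when $N$ is an annulus \cite{GGP1} or a disk \cite{GGP2}, and have announced $n$ for the disk \cite{GGP3}. Convex symmetric hypersurfaces in $\R^{2n}$ are treated in \cite{LZZ, LZ}. Our first result needs no such restriction.

\begin{theorem}\label{two}
Every well contains at least two brake orbits.
\end{theorem}

The planar harmonic oscillator with irrational frequency ratio has exactly two. Our second result brings in the homology of the well in all degrees. Let $\F=\Z/2$ and
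$$b(N)=\dim H^*(N;\F)=\dim H^*(N,\partial N;\F).$$
Call a brake orbit \textbf{nondegenerate} if no eigenvalue of its linearized Poincar\'e map is a root of unity. In Section 4 we attach to each brake orbit $\gamma$ a number $\mu(\gamma)\geq 1$, its mean index per traversal.

\begin{theorem}\label{betti}
Suppose that a well $N$ contains finitely many brake orbits, all nondegenerate. Then
$$\sum_\gamma \frac{1}{\mu(\gamma)}\geq b(N),$$
and the number of brake orbits is at least $b(N)+1$.
\end{theorem}

The displayed inequality is an equality for nonresonant harmonic oscillators in every dimension. We do not prove that every well contains $n$ brake orbits, nor that a noncontractible well contains infinitely many.

Let us describe the proof. We associate to the well a family of Floer groups $Y(t)$, indexed by the action. For small $t$ we have $Y(t)=H^*(N,\partial N)$, and every class disappears within a bounded time. Time reversal acts on the space underlying $Y(2t)$, and its fixed set gives $Y(t)$. By Smith theory, $\dim Y(t)$ equals its maximum $D\geq b(N)$ on arbitrarily long intervals. On such an interval the sum of the degrees of a basis of $Y(t)$ grows at a known rate. The main point is to bound the contribution of one brake orbit to this growth. The even iterates are fixed by time reversal, so Lusternik--Schnirelmann theory does not control them; we control them by counting focal points. A single orbit can then account for the growth only if it is a totally degenerate maximum. We exclude this case by pulling back an explicit family of paths.

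Several ingredients come from earlier work. The use of Smith theory on filtered Floer groups to find periodic orbits follows Shelukhin \cite{She}; see \cite{All} for generating functions. The device of multiplying an interval of maximal dimension by powers of a prime is due to \c{C}ineli, Ginzburg and G\"urel \cite{CGG}. It is also central to the recent solution of the closed geodesic problem for finite fundamental groups in \cite{CDZ} (see also \cite{OAI, Wan}), where time reversal fixes no orbit. Equivariant Floer homology was applied to symmetric orbits in \cite{KKK}. The last section adapts an argument of Hingston \cite{Hin} for closed geodesics.

\section{Chords of a Well}

In this section we set up notation. Let $W=\{H\leq0\}\cap T^*N$, $\Sigma=\partial W$ and $\rho(q,p)=(q,-p)$. Only $W$ matters, so we may assume that $Q$ is closed and connected. We identify $Q$ with the zero section. Cohomology has coefficients in $\F$. \emph{We assume throughout that there are finitely many brake orbits.}

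Put $\nabla V=H_{pp}(q,0)\,dV$ and
$$\lambda=p\,dq-\ep\, d\big(p(\nabla V)\big).$$
On $\Sigma$ we have $\lambda(X_H)=p\cdot H_p+\ep\, dV(\nabla V)+\ep\, O(|p|^2)$, which is positive for small $\ep>0$. Thus $\alpha=\lambda|_\Sigma$ is a contact form whose Reeb field $R$ is a positive multiple of $X_H$. We have $\rho^*\lambda=-\lambda$. The Liouville field $Z$ is the sum of $p\,\partial_p$ and the cotangent lift of $\ep\nabla V$, so its flow is linear on fibers. It defines a collar $\Sigma\times[1-\eta,1]\subset W$, with $\eta<\frac12$, on which $\lambda=r\alpha$.

A brake orbit $\gamma$ is a Reeb trajectory that meets $\partial N$ only at its ends. The two ends are distinct, since otherwise $\rho$ would fix the midpoint. We label them by $e\in\{0,1\}$, and call $\ell=\int_\gamma\alpha$ the \textbf{length} of $\gamma$. Let $\gamma^k_e$ be the trajectory of length $k\ell$ starting at the end $e$. These are all the Reeb chords of $\partial N$. Time reversal interchanges $\gamma_0^k$ and $\gamma_1^k$ when $k$ is odd, and fixes each when $k$ is even.

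Choose a smooth function $h$ such that:
\begin{itemize}
\item $h$ is a negative constant for $r\leq 1-\eta$, and $h=0$ for $r\geq1$;
\item $h''>0$ on $(1-\eta,1-\frac\eta2)$, and $h''<0$ on $(1-\frac\eta2,1)$;
\item $h''/h'\to\infty$ as $r\downarrow1-\eta$.
\end{itemize}
Let $G=h(r)$, extended by constants to $T^*Q$, and let $\phi^\tau$ be its flow. A \textbf{$\tau$-chord} is a trajectory of $G$ of duration $\tau$ with both ends on $Q$. Its action is $\int p\,dq-G\,dt$. The nonconstant $\tau$-chords are the chords $\gamma^k_e$ placed at a radius with $\tau h'(r)=k\ell$. The action of such a chord is $\tau a(r)$, where $a=rh'-h$. On each half of the collar the action is a function of the length, with derivative $r>\frac12$.

Since $a$ is bounded away from $0$ for $r\leq1-\frac\eta2$, there are $t_0>0$ and an increasing function $A$ with $A(0)=0$ and the following property. The $\tau$-chords with action in $(0,\tau A(t_0))$ are the Reeb chords of length $t<\tau t_0$. Each occurs once, at a radius where $h''<0$, and has action $\tau A(t/\tau)$.

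\section{Floer Groups of a Well}

\subsection{Basic Construction}
We replace the action functional by a generating function. We use the following facts \cite{Sik, Vit2, The}. For $\tau$ in any interval $[0,\tau_1]$ there is a smooth family of functions $S_\tau(q,\xi)$ on $E=Q\times\R^d$ such that $\{\partial_\xi S_\tau=0\}$ is cut out transversally and is mapped diffeomorphically onto $\phi^\tau(Q)$ by $(q,\partial_qS_\tau)$. The function $S_0$ is a nondegenerate quadratic form in $\xi$, and $S_\tau-S_0$ is constant outside a compact set. Such generating functions are unique up to stabilization, fiberwise diffeomorphism and constants. The same uniqueness holds for germs.

We fix the constants so that $S_\tau$ equals the action of the corresponding trajectory on $\{\partial_\xi S_\tau=0\}$. The critical points of $S_\tau$ are then the $\tau$-chords, and the critical values are their actions. We subtract the index of $S_0$ from all indices and degrees.

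\begin{definition}
Let $0<t<\tau t_0$. If $t$ is \textbf{regular}, that is, not the length of a chord, put
$$Y(\tau,t)=H^*\big(E,\{S_\tau\leq\tau A(t/\tau)\}\big).$$
For any $t$ and any set $\B$ of brake orbits, define $Y(\tau,t,\B)$ by the same formula after a small perturbation of $S_\tau$. The perturbation is locally constant near the critical points. It lowers the chords of length $t$ that belong to $\B$, and raises the other chords of length $t$.
\end{definition}

Let $C_e^k$ be the local cohomology of the isolated critical point $\gamma_e^k$, and put
$$C^k=C^k_0\oplus C^k_1,\qquad c_k=\tfrac12\dim C^k.$$
By \cite{GM}, $C^k_e$ is the local cohomology of the \textbf{reduced function} on the kernel of the Hessian, shifted by the index. A function of $\nu$ variables has local cohomology in degree $\nu$ only at a strict maximum, and then its local cohomology is one dimensional. For $t=k\ell$ we write $Y_-=Y(\tau,t,\emptyset)$ and $Y_+=Y(\tau,t,\{\gamma\})$. We have an exact sequence
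\begin{equation}\label{seq}
\cdots\to Y_+^*\to Y_-^*\xrightarrow{\ \beta_k\ }(C^k)^*\to Y_+^{*+1}\to\cdots,
\end{equation}
and a similar one for every $\B$.

The next lemma is the form that Viterbo's theorem takes for a well.

\begin{lemma}\label{vit}
(a) For small $t>0$ we have $Y(\tau,t)\cong H^*(N,\partial N)$.

(b) There is a constant $K$, independent of $\tau$, such that $Y(\tau,t')\to Y(\tau,t)$ vanishes whenever $t'\geq t+K$.
\end{lemma}

\begin{proof}
(a) The positive critical values stay away from $0$ when $\tau$ varies in a compact subset of $(0,\infty)$. So we may take $\tau$ small. Then $\phi^\tau(Q)$ is the graph of $du_\tau$, where $u_0=0$ and $\partial_\tau u_\tau=-G(q,du_\tau)$. The function $u_\tau$ is positive in the interior of $N$ and zero elsewhere. It has no small positive critical values, so $H^*(Q,\{u_\tau\leq\delta\})=H^*(N,\partial N)$ for small $\delta$.

(b) Choose $f:Q\to\R$ with no critical points in $N$, and scale it so that the graph of $df$ misses $W$. The critical points of $S_\tau-f$ then come from constant chords outside $N$, so its critical values are at most $|f|=\max_Q|f|$. For $v>0$ we have
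$$\{S_\tau\leq v\}\subset\{S_\tau-f\leq v+|f|\}\subset\{S_\tau\leq v+2|f|\},$$
and the middle set is a deformation retract of $E$. Take $K=4|f|$.
\end{proof}

In particular, there is at least one brake orbit.

\subsection{Doubling}
For $0\leq s\leq\tau$ consider
$$F_s(q,\xi,\xi')=S_{\tau+s}(q,\xi)+S_{\tau-s}(q,\xi').$$
Since $G\circ\rho=G$, the critical points of $F_s$ are the $2\tau$-chords, and the critical values are their actions. These do not depend on $s$, and $F_\tau$ is a stabilization of $S_{2\tau}$. Hence $F_0$ computes the groups $Y(2\tau,2t,\B)$, the local groups and the sequences \eqref{seq}.

The function $F_0$ is invariant under the exchange of $\xi$ and $\xi'$, which acts on chords by time reversal. Its restriction to the fixed set is $2S_\tau$. We use invariant perturbations, and write $\hat Y$ and $\hat C$ for the resulting equivariant cohomology groups. They are finitely generated graded modules over $H^*(B\Z/2)=\F[w]$.

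\begin{lemma}\label{smith}
We have $\dim Y(2\tau,2t,\B)\geq\dim Y(\tau,t,\B)$. If equality holds, then $\hat Y(2\tau,2t,\B)$ is free, and its quotient by $w$ is $Y(2\tau,2t,\B)$.
\end{lemma}

\begin{proof}
By the localization theorem, the restriction
$$\hat Y(2\tau,2t,\B)\to Y(\tau,t,\B)[w]$$
becomes an isomorphism when $w$ is inverted. By the Gysin sequence, $\dim Y$ is the rank of $\hat Y$ plus twice the number of its cyclic torsion summands.
\end{proof}

The same two facts apply to the local groups.

\section{Iteration of a Brake Orbit}

\subsection{The Index}
Fix a brake orbit $\gamma$. The linearized flow of $G$ preserves the splitting $\ker\alpha\oplus\langle R,Z\rangle$. On the second summand it is the shear $R\mapsto R$, $Z\mapsto Z+trh''R$.

We compare this splitting with the vertical bundle. Let $U_t\subset T\Sigma$ be the space of vertical vectors that annihilate $\dot q$. At a point of rest $\dot q$ has a simple zero, so $U_t$ extends smoothly there. The projection $\bar U_t$ of $U_t$ along $R$ is a Lagrangian subbundle of $\ker\alpha$. The crossing form of the linearized Reeb flow with $\bar U_t$ is a positive multiple of $H_{pp}|_{U_t}$. At the ends of $\gamma$, the spaces $T\partial N$ and $\bar U_t=U_t$ are the two eigenspaces of $d\rho$ on $\ker\alpha$.

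Trivialize $\ker\alpha$ along $\gamma$ so that $\bar U_t$ is vertical and $T\partial N$ is horizontal at both ends. By positivity, the linearized Reeb flow is the Jacobi equation of an index form $I$ on $H^1([0,1],\R^{n-1})$ with positive leading coefficient. Reflecting in the integers, we obtain the form $I^k_e$ of $\gamma^k_e$ on $H^1([0,k],\R^{n-1})$, with both ends free.

\begin{definition}
Let $d^k_e$ and $\nu^k_e$ be the index and nullity of $I_e^k$ on the fields that vanish at $k$. The \textbf{spread} is
$$\sigma_k=\max_e\,(d^k_e+\nu^k_e)-\min_e\, d^k_e.$$
\end{definition}

\begin{lemma}\label{index}
Consider a $\tau$-chord lying over $\gamma^k_e$. The Hessian of $S_\tau$ has index $k+\ind I^k_e$ if $h''<0$, and $k+1+\ind I^k_e$ if $h''>0$. In both cases it has the same nullity as $I_e^k$. The Hessian in the variable $\xi$ has index $k+d^k_e$ and nullity $\nu^k_e$.
\end{lemma}

\begin{proof}
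These indices are Maslov indices of the path $d\phi^t(TQ)$, measured against the vertical bundle, with a horizontal or a vertical final condition \cite{Vit1}. They are additive under direct sums, and invariant under deformations that preserve the intersections at the ends. When the crossing form is positive, they are the Morse indices of the second variation, with a free or a fixed final end \cite{Dui}.

The vertical space determines a line in the plane $U_t^\omega/U_t$. This line is $\langle R\rangle$ exactly at the points of rest. It always crosses $\langle R\rangle$ in the same direction, determined by the sign of $H_{pp}(dV,dV)$. Deforming $U_t$ linearly to $\bar U_t$, we deform the vertical bundle to the sum of $\bar U_t$ and a line in $\langle R,Z\rangle$ that makes half a turn on each traversal.

The summand $\ker\alpha$ contributes the form $I^k_e$. The other summand is that of a one dimensional harmonic oscillator with a shear, which we may take to be small. Without shear, its form is $\int_0^k \dot x^2-\pi^2x^2$. With one end fixed, this form has index $k$ and is nondegenerate. With both ends free, it has index $k$ and kernel $\cos\pi t$. The shear makes this direction positive if $h''<0$, and negative if $h''>0$.
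\end{proof}

\begin{lemma}\label{spread}
There is a number $m\geq0$ such that $\ind I^k_e$ and $d^k_e$ equal $km+O(1)$. Moreover:

(a) For even $k$, the numbers $d^k_e$ and $\nu^k_e$ do not depend on $e$.

(b) The sum of $\sigma_k$ over any $L$ consecutive integers is at most $mL+O(1)$.

(c) If $m=0$, then $I\geq0$.
\end{lemma}

\begin{proof}
On intervals of even length, the index with both ends fixed is superadditive, and the index with both ends free is subadditive. They differ by at most $2(n-1)$. This gives $m$.

(a) Consider the form on the fields with $x(t+2k)=-x(t)$. The fields that are even under reflection in $e$ give the problem defining $d^k_e$ and $\nu^k_e$. For even $k$, translation by $k$ preserves the form and anticommutes with this reflection. So the even fields carry half of the total index and half of the total nullity.

(b) Extension by zero, together with uniqueness for the Jacobi equation, gives $d^k_e+\nu^k_e\leq d^{k+1}_e$. For even $k$ we get $\sigma_k=\nu^k$ and $\sigma_{k+1}\leq d^{k+2}-d^k-\nu^k$. The sum telescopes.

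(c) Suppose that $I(x)<0$. Reflect $x$ many times and cut it off at both ends. This gives a negative field with fixed ends, so $m>0$ by superadditivity.
\end{proof}

We put $\mu(\gamma)=1+m$. By Lemma \ref{index}, $C^k$ lives in degrees $k\mu(\gamma)+O(1)$.

\subsection{The Local Groups}

\begin{lemma}\label{local}
There is an integer $M$ such that $\dim C^k_e=\dim C_e^{\gcd(k,M)}$ for all $k$. These dimensions do not depend on $\tau$.
\end{lemma}

\begin{proof}
This is the argument of Gromoll and Meyer. The chord remains uniformly isolated as $\tau$ varies, so we may place all the iterates at one radius. Let $g(q,q',\zeta)$ be a local generating function for the flow along one traversal. By reversibility, it also generates the return trip. The sum $\Phi_k$ of $k$ copies of $g$, joined alternately at $q'$ and at $q$, is a local generating function for $\phi^\tau(Q)$. So it computes $C^k_e$ up to a shift.

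Now $2\Phi_k$ is the restriction, to symmetric configurations, of a function on periodic configurations with dihedral symmetry. For $j\mid k$, the iterates of configurations for $\Phi_j$ form the fixed set of a subgroup. Hence the gradient of $\Phi_k$ is tangent to this set, on which $\Phi_k=(k/j)\Phi_j$. If the nullities of $\Phi_k$ and $\Phi_j$ agree, so do their reduced functions, up to a positive factor \cite{GM}.

Let $P$ be the linearized Poincar\'e map at the end $e$. The kernel of the Hessian of $\Phi_k$ is $T\partial N\cap\ker(P^k-1)$. So we may take for $M$ the least common multiple of the orders of those eigenvalues of $P$ that are roots of unity.
\end{proof}

\section{The Sum of the Degrees}

\subsection{Intervals of Maximal Dimension}
From now on $\tau$ is large and $t<\tau t_0/2$. By Lemma \ref{vit}(b), $Y(\tau,t)$ injects into the cohomology of an action window of bounded length. By Lemma \ref{local}, its dimension is bounded. Furthermore, each degree in which it is nonzero has the form
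\begin{equation}\label{deg}
t\,\mu(\gamma)/\ell(\gamma)+O(1)
\end{equation}
for some $\gamma$. Both bounds are uniform in $\tau$ and $t$.

Let $D$ be the maximum of $\dim Y(\tau,t)$ over all such $\tau$ and regular $t$. Lemma \ref{vit}(a) gives $D\geq b(N)$. Fix $\tau$ and an open interval $T$ of regular values on which the maximum is attained.

\begin{lemma}\label{sat}
For $i\geq0$, $t\in2^iT$ and any $\B$, we have $\dim Y(2^i\tau,t,\B)=D$. Each map $\beta_k$ at the length $t$ has rank $c_k$. If several brake orbits have chords of length $t$, the image of $Y_-$ in the sum of their local groups is the sum of the separate images.
\end{lemma}

\begin{proof}
By Lemma \ref{smith}, all these dimensions are at least $D$. They equal $D$ when $\B$ is empty or consists of all the brake orbits, since these groups also occur at regular values. By \eqref{seq}, the inequality for $\B=\{\gamma\}$ says that $\rk\beta_k\leq c_k$. The equality for the full set says that the combined map has rank equal to the sum of the $c_k$. This rank is at most the sum of the separate ranks, so equality holds throughout.
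\end{proof}

For a graded vector space, let $s$ denote the sum of the degrees of a homogeneous basis. For a finitely generated graded $\F[w]$-module, let $s$ be the sum of the degrees of a basis modulo torsion, minus the dimension of the torsion. The Hilbert series of the module is $\rk/(1-z)-s+o(1)$ as $z\to1$. Hence $s$ is additive in short exact sequences.

\begin{definition}
For $k\ell\in2^iT$, the \textbf{jump} is $J_k=s(Y_+)-s(Y_-)$, computed at the duration $2^i\tau$.
\end{definition}

By \eqref{seq} and Lemma \ref{sat},
\begin{equation}\label{jump}
J_k=c_k+s(\coker\beta_k)-s(\im\beta_k).
\end{equation}
In particular, the jumps are bounded. Shrink $T$ so that the intervals $2^iT$ are disjoint, and put $K_i=\{k:k\ell\in2^iT\}$. The set $K_0$ is empty. So any $k\in K_i$ can be halved until it is odd without leaving these sets. At every stage Lemma \ref{smith} shows that $\hat Y_\pm$ are free of rank $D$.

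\subsection{Estimates for the Jumps}

\begin{lemma}\label{odd}
Let $k\in K_i$ be odd. Then $J_k=c_k$, and both components $Y_-\to C^k_e$ of $\beta_k$ are surjective.
\end{lemma}

\begin{proof}
The two chords are interchanged, so $\hat C^k\cong C^k_e$ with $w$ acting by zero. The connecting map from this module to the free module $\hat Y_+$ vanishes. We obtain an exact sequence $0\to\hat Y_+\to\hat Y_-\to C^k_e\to0$, and both claims follow.
\end{proof}

Next let $2k\in K_i$. Consider the equivariant version $\hat\beta:\hat Y_-\to\hat C^{2k}$ of $\beta_{2k}$. Its cokernel embeds in $\hat Y_+$, so it is free. Restriction to the fixed set gives a map $\hat C^{2k}\to C^k[w]$, and after inverting $w$ it identifies $\hat\beta$ with $\beta_k\otimes\F[w^{\pm1}]$. Therefore
\begin{equation}\label{pre}
\im\hat\beta\ \text{ is the full preimage of }\ (\im\beta_k)[w]\subset C^k[w].
\end{equation}

\begin{lemma}\label{even}
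We have $J_{2k}\leq J_k+c_{2k}\,\sigma_k$.
\end{lemma}

\begin{proof}
At $\gamma^{2k}_e$, the Hessian of $F_0$ normal to the fixed set is twice the Hessian in $\xi$ at $\gamma^k_e$. By Lemma \ref{index}, it has nullity $\nu=\nu^k_e$, and its negative space has dimension $a_e=d^k_e+\mathrm{const}$. The constant does not depend on $e$.

Apply the equivariant splitting lemma and the Thom isomorphism. The restriction $\hat C^{2k}_e\to C^k_e[w]$ becomes $w^{a_e}$ times the restriction map for the reduced function. In the kernel of the Hessian, the complement of the fixed set maps equivariantly to $S^{\nu-1}$. So $w^\nu$ annihilates the cohomology relative to the fixed set, and hence the kernel and cokernel of the reduced restriction map.

Let $\Theta$ be the torsion of $\hat C^{2k}$, and let $a=\min_e a_e$. We conclude that $w^{\sigma_k}\Theta=0$ and
$$w^{a+\sigma_k}C^k[w]\subset\hat C^{2k}/\Theta\subset w^aC^k[w].$$
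By the Gysin sequence, $\Theta$ has $c_{2k}-c_k$ cyclic summands. The image and cokernel of $\beta_k$ both have dimension $c_k$. So \eqref{pre} gives
\begin{align*}
s(\im\hat\beta)&\geq s(\im\beta_k)+ac_k-(c_{2k}-c_k)\sigma_k,\\
s(\coker\hat\beta)&\leq s(\coker\beta_k)+(a+\sigma_k)c_k.
\end{align*}
Here we use unnormalized degrees, which do not change the jumps. By additivity, $J_{2k}=c_k+s(\coker\hat\beta)-s(\im\hat\beta)$. Now compare with \eqref{jump}.
\end{proof}

\begin{lemma}\label{nondeg}
If $\gamma$ is nondegenerate, then $J_k\leq1$ for all $k\in K_i$.
\end{lemma}

\begin{proof}
Each $C^k_e$ has a single generator $y_e$. We claim that $\im\beta_k$ is spanned by the sum of those $y_e$ that have maximal degree. By \eqref{jump}, this implies the lemma. For odd $k$ the claim follows from Lemma \ref{odd}.

Assume the claim for $k$. The module $\hat C^{2k}$ is free on the classes $x_e=w^{a_e}y_e$, and $\im\beta_{2k}$ is the reduction of $\im\hat\beta$ modulo $w$. Suppose that $y_0$ and $y_1$ have the same degree. By \eqref{pre}, $\im\hat\beta$ is generated by $w^{\max a_e}(y_0+y_1)$. This reduces to the sum of the $x_e$ of maximal degree.

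Suppose instead that one generator $y_e$ has larger degree. Then $k$ is even, so $a_0=a_1$ by Lemma \ref{spread}(a). Hence $x_e$ has larger degree, and it generates $\im\hat\beta$.
\end{proof}

\section{Counting Brake Orbits}

\begin{proof}[Proof of Theorem \ref{betti}]
Group the brake orbits according to the value of $\vartheta=\mu/\ell$. Let $i$ be large and $t\in2^iT$. By \eqref{deg}, $Y(2^i\tau,t)$ splits into summands that live in degrees $\vartheta t+O(1)$. By Lemma \ref{sat}, each summand has constant dimension $D_\vartheta$ on this interval. Its sum of degrees changes by the jumps of the orbits in its group. By Lemma \ref{nondeg},
$$D_\vartheta\,\vartheta\,|2^iT|\leq\sum_{\mu/\ell=\vartheta}\frac{|2^iT|}{\ell(\gamma)}+O(1).$$
Divide by $\vartheta|2^iT|$, sum over $\vartheta$, and let $i\to\infty$. We get $\sum1/\mu(\gamma)\geq D\geq b(N)$.

Suppose that there are at most $b(N)$ brake orbits. Then there are exactly $b(N)=D$, and each has $m=0$. By Lemmas \ref{index} and \ref{spread}(c), $\gamma^k_e$ has index $k$. Since $D=b(N)$, we may apply Lemma \ref{sat} to an interval $T$ with left end $0$, and choose $i$ so that $2^iT$ contains the length of every brake orbit. The first chords of each orbit remove one class of degree $1$ from $Y$, while all new classes have degree at least $2$. Hence $\dim H^1(N,\partial N)\geq b(N)$. This is impossible, since $n\geq2$ and $H^n(N,\partial N)\neq0$.
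\end{proof}

We now drop the nondegeneracy assumption.

\begin{lemma}\label{one}
Suppose that $\gamma$ is the only brake orbit. Then $I\geq0$, the nullity of $I$ is $n-1$, and the reduced function at $\gamma^1_e$ has a strict maximum.
\end{lemma}

\begin{proof}
By Lemma \ref{sat}, $c_k\leq D$ for $k\in K_i$. Define
$$\delta_k=D-J_k\ \ (k\text{ odd}),\qquad \delta_{2k}=J_k+D\sigma_k-J_{2k}.$$
These integers are nonnegative by Lemmas \ref{odd} and \ref{even}. We have
$$J_k=D+D\sum_{j\geq1}\sigma_{k/2^j}-\sum_{j\geq0}\delta_{k/2^j},$$
where the sums run over the $j$ with $2^j\mid k$. By Lemma \ref{spread}(b),
$$\sum_{k\in K_i}\sum_{j\geq1}\sigma_{k/2^j}=\sum_{j=1}^i\ \sum_{k\in K_{i-j}}\sigma_k\leq m|K_i|+O(i).$$
On the other hand, \eqref{deg} gives
\begin{equation}\label{total}
\sum_{k\in K_i}J_k=D(1+m)|K_i|+O(1).
\end{equation}
Call $k$ \textbf{tight} if all the $\delta_{k/2^j}$ vanish. It follows that all but $O(i)$ elements of $K_i$ are tight. Since $|K_i|$ grows like $2^i$, some tight $k$ is prime to $2M$. For this $k$, Lemmas \ref{local} and \ref{odd} give $c_1=c_k=D$.

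We claim that if $k$ is tight, then $J_k=D$ and both components $Y_-\to C^k_e$ are isomorphisms. For odd $k$ this is Lemma \ref{odd}. Let $2k$ be tight, and assume the claim for $k$. Each $\hat C^{2k}_e$ has rank $D$. Since $c_{2k}\leq D$, both are free. Each component $\hat Y_-\to\hat C^{2k}_e$ becomes an isomorphism after inverting $w$, so it is injective. Thus $s(C^{2k}_e)\leq s(Y_-)$, with equality only if the component is an isomorphism. Since $\beta_{2k}$ has rank $D$, formula \eqref{jump} gives
$$J_{2k}=D+s(C^{2k}_0)+s(C^{2k}_1)-2s(Y_-)\leq D.$$
Tightness gives $J_{2k}\geq J_k=D$. So equality holds, and the claim follows.

The jumps are bounded, so $\sum_{K_i}J_k=D|K_i|+O(i)$. Comparing with \eqref{total}, we find $m=0$. Hence $I\geq0$, and $\gamma^1_e$ has index $1$.

Finally, consider \eqref{seq} for $k=1$, where $Y_-=H^*(N,\partial N)$. We have
$$D\geq\dim Y_+=b(N)+2D-2\rk\beta_1.$$
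As $D\geq b(N)$, the map $\beta_1$ must be injective. So $C^1_e$ is nonzero in degree $n$, and the reduced function has local cohomology in degree $n-1$. It depends on at most $n-1$ variables. Hence it depends on exactly $n-1$, and has a strict maximum.
\end{proof}

\section{The Degenerate Maximum and the Pullback of Cycles}

To prove Theorem \ref{two}, we assume that $\gamma$ is the only brake orbit and derive a contradiction from Lemma \ref{one}. We will construct a cycle out of paths in $Q$, and attach to each path the negative space of $S_0$. This is the analogue, for generating functions, of the pullback in \cite{Lip}.

\subsection{Pulling Back Paths}
We place $\gamma$ at a radius $r_0$ near $1-\eta$. The level sets of $r$ are fiberwise strictly convex, and $h''/h'\to\infty$. So there is an $r_1$ such that $G$ is fiberwise convex inside the hypersurface $r=r_1$, with $G_{pp}>0$ for $1-\eta<r\leq r_1$. Let $W'$ be a compact $\rho$-invariant neighborhood of $W$, and put
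$$L(q,v)=\max\{p\cdot v-G(q,p):(q,p)\in W'\}.$$
As $r_0\downarrow1-\eta$, the velocity of the orbit tends to $0$. So we may fix $r_0$ such that, along the orbit, the maximum is attained only at the momentum of the orbit, and is nondegenerate. Then $L$ is smooth, even and strictly convex in $v$ on a neighborhood $\mathcal O\subset TQ$ of the orbit. For a path $x$ with $(x,\dot x)\in\mathcal O$, let $\A(x)=\int L(x,\dot x)\,dt$.

\begin{lemma}\label{lift}
To each piecewise smooth path $x:[0,\tau]\to Q$ with $(x,\dot x)\in\mathcal O$, and each $\xi\in\R^d$, we can assign a point $j(x,\xi)\in E$ over $x(\tau)$ such that
$$S_\tau(j(x,\xi))\leq\A(x)+S_0(\xi).$$
This point depends smoothly on parameters. If $x$ is the projection of a $\tau$-chord at the radius $r_0$, then $j(x,0)$ is the corresponding critical point.
\end{lemma}

\begin{proof}
The function $\partial_tS_t+G(q,\partial_qS_t)$ vanishes on the transverse zero set of $\partial_\xi S_t$. Near this set it therefore equals $-\partial_\xi S_t\cdot B$ for some smooth $B(t,q,\xi)\in\R^d$. For $(q,v)\in\mathcal O$ we obtain
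$$\partial_tS_t+\partial_qS_t\cdot v+\partial_\xi S_t\cdot B\leq L(q,v).$$
Away from the zero set, the same inequality holds when $B$ is a large negative multiple of $\partial_\xi S_t$. Patch these two choices with a partition of unity. Solve $\dot\xi=B(t,x(t),\xi)$ with the given initial value, and put $j=(x(\tau),\xi(\tau))$. Integrating the inequality gives the estimate.

Near the zero set, $S_t$ solves the Hamilton--Jacobi equation of $G(q,p)+\pi\cdot B$, where $\pi$ is dual to $\xi$. The characteristics with $\pi=0$ are the trajectories of $G$, lifted by $\dot\xi=B$. This proves the last claim.
\end{proof}

\subsection{A Family of Paths}
Let $\tau_0=\ell/h'(r_0)$ be the duration of one traversal, and let $\A_0$ be its action.

We first check that the reduced function also has a strict maximum at the radius $r_0$. Near the end of $\gamma$, choose coordinates with $\alpha=d\theta+y\,dx$ and $\partial N=\{\theta=y=0\}$. Then $(x,r;ry,-\theta)$ are cotangent coordinates along $Q$. Since the nullity is $n-1$, the time $\ell$ Reeb flow carries $\partial N$ to a Legendrian graph. In these coordinates $\phi^\tau(Q)$ is therefore the graph of the differential of $rf(x)-\tau h(r)$, where $f(0)=\ell$ and $f$ does not depend on the radius. When $h''\neq0$, eliminating $r$ leaves an increasing function of $f$. The local cohomology of the reduced function does not depend on the choice of cotangent coordinates, as one sees by deforming one choice to another. So the strict maximum persists.

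We use coordinates along the projection of $\gamma$ in order to add vector fields to paths. The kernel of the second variation $\A''$ projects isomorphically onto $T\partial N$ at either end. So for small $u\in\R^{n-1}\cong T\partial N$ there is a unique nearby path $x_u$ that is critical for $\A$ among the paths starting on the line $u+\R Z$. The action of broken extremals is a local generating function, so $u\mapsto\A(x_u)$ is the reduced function. It has a strict maximum at $0$.

We need two more negative directions. At the ends, $Z$ is tangent to $Q$ and points out of $N$, while $R$ is a negative multiple of the vertical vector $dV$. Let $v$ be the Jacobi field with initial value $Z$. Its final value in $T(T^*Q)$ is $Z$ plus a positive multiple of $R$. Hence $\A''(v,v)<0$, and $v$ is $\A''$-orthogonal to every field that vanishes at the final end. Let $v_0$ be a field equal to $Z$ at the initial end and to $0$ at the final end. The velocity $\dot x_0$ is a Jacobi field that vanishes at both ends, so $\A''(\dot x_0,\dot x_0)=0$ and $\A''(\dot x_0,v_0)\neq0$. Adding a multiple of $\dot x_0$ to $v_0$, we make $\A''(v_0,v_0)$ negative. Put $v_1=v-v_0$. Then $\A''$ is negative definite on the span of $v_0$ and $v_1$, and $d\A$ vanishes on this span at each $x_u$. So there are $c,\ep_0>0$ such that the path $x_{u,z,z'}=x_u+zv_0+z'v_1$ satisfies
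\begin{equation}\label{fam}
\A(x_{u,z,z'})\leq\A(x_u)-c(z^2+z'^2)\qquad\text{for }|u|,|z|,|z'|\leq\ep_0.
\end{equation}
The initial point of this path depends only on $(u,z)$, and its final point only on $(u,z')$.

\begin{proof}[Proof of Theorem \ref{two}]
Let $\tau=k\tau_0$. Given $u$ and $z=(z_0,\dots,z_k)$, let $X(u,z)$ be the path that follows $x_{u,z_0,z_1}$, then the reverse of $x_{u,z_2,z_1}$, and so on for $k$ traversals. Let $\Delta^-$ be the disk $\{S_0\geq-1\}$ in the negative space of $S_0$. For a small $\ep_1>0$, put
$$\Delta=\{|u|\leq\ep_1\}\times[-\ep_0,\ep_0]^{k+1}\times\Delta^-,\qquad \psi(u,z,\xi)=j(X(u,z),\xi).$$
By Lemma \ref{lift} and \eqref{fam},
\begin{equation}\label{top}
S_\tau\circ\psi\leq k\A(x_u)-c|z|^2+S_0(\xi).
\end{equation}
Thus $\psi(0)$ is the critical point over $\gamma^k_0$, with value $k\A_0$, and $S_\tau\circ\psi<k\A_0$ away from $0$.

We claim that $\psi$ represents a nonzero local homology class at this point. By \eqref{top}, a vector in $\ker d\psi(0)$ has no $z$ or $\xi$ component. A nonzero $u$ component moves the final point of the path. So $d\psi(0)$ is injective, and the Hessian of $S_\tau$ is nonpositive on its image. The form $I^k_0$ is nonnegative with nullity $n-1$. By Lemma \ref{index}, the index and the nullity add up to $n+k$, which is the normalized dimension of $\Delta$. Use the splitting lemma and project out the positive directions. This turns $\psi$ into a local diffeomorphism at $0$, and maps $\{S_\tau<k\A_0\}$ into the complement of the origin. The claim follows. Hence $\psi$ is nonzero in
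$$H_{n+k}\big(\{S_\tau\leq k\A_0\},\{S_\tau\leq k\A_0-\delta\}\big)$$
for small $\delta>0$.

Next we contract this cycle. Fix $u_*$ with $|u_*|=\ep_1$. Keep the parameter $u$ on the first $\lfloor k/2\rfloor$ traversals, and replace it by $(1-s)u+su_*$ on the others, for $0\leq s\leq1$. Close the resulting gap by adding an affine function of time to one traversal. This correction has $C^1$ norm $O(\ep_1)$. It changes the action by at most $C\ep_1$, where $C$ does not depend on $k$. Choose $\ep_1$ so small that
$$C\ep_1<\min(c\ep_0^2,\,1,\,\ell/2).$$
Then take $k$ so large that
$$(k/2-2)\min_{|u|=\ep_1}\big(\A_0-\A(x_u)\big)>C\ep_1.$$
Applying $j$, we get a homotopy of $\psi$ in $\{S_\tau\leq k\A_0+C\ep_1\}$. The boundary of $\Delta$ stays strictly below the level $k\A_0$. On the face $|u|=\ep_1$ this is due to the first half of the path, and on the other faces to the terms in $z$ and $\xi$. For $s=1$, the second half of the path puts all of $\Delta$ strictly below this level.

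It follows that $S_\tau$ has a critical point with value in $(k\A_0,k\A_0+C\ep_1]$ and with local homology in degree $n+k+1$. Its index is at most $n+k+1$, and its radius $r$ satisfies $a(r)=a(r_0)+O(1/k)$.

The function $a$ increases on the inner half of the collar and decreases on the outer half. So $r$ is close either to $r_0$ or to the unique $r_2$ in the outer half with $a(r_2)=a(r_0)$. Near $r_0$, the actions of chords of different lengths differ by at least $\ell/2>C\ep_1$. So $r$ is close to $r_2$. As $r_0\downarrow1-\eta$, the slope $h'(r_0)$ tends to $0$ while $h'(r_2)$ has a positive limit. We may therefore assume that $r_0$ was chosen with $h'(r_2)>2h'(r_0)$. For large $k$, the new chord then makes at least $2k$ traversals. By Lemma \ref{index}, its index is at least $2k>n+k+1$. This contradiction proves the theorem.
\end{proof}

\end{document}
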